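\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathbb{C}}

\title[Sharp upper bound on characters]{Sharp upper bound on the characters of the symmetric groups for arbitrary Young diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be a Young diagram with $n$ boxes whose longest row or column has length $A$. We prove that for every permutation $\pi\in S_n$
$$ \left|\frac{\Tr\rho^\lambda(\pi)}{\Tr\rho^\lambda(e)}\right| \leq \left(\frac{A+C\sqrt{n-A}}{n}\right)^{|\pi|},$$
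where $C$ is a universal constant and $n-|\pi|$ is the number of cycles of $\pi$. The coefficient $1$ in front of $A$ is optimal. This inequality follows from a finer one: the character is bounded by Thoma's product over the cycles of $\pi$, with the signs removed and with the rows and columns lengthened by $O(\sqrt{n-A})$. The proof expresses characters as Grassmann integrals and estimates them by operator norms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Characters on long permutations}

The asymptotics of the irreducible characters of $S_n$ on a fixed permutation is well understood. Many applications, however, need estimates which remain valid when the permutation grows together with the Young diagram. In this article we give such an estimate with no restriction on either of them.

For a Young diagram $\lambda$ with $n$ boxes, the \emph{character} will mean the ratio
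$$ \chi^\lambda(\pi)=\frac{\Tr\rho^\lambda(\pi)}{\Tr\rho^\lambda(e)},$$
where $\rho^\lambda$ is the corresponding irreducible representation. We denote by $\lambda_j$ and $\lambda'_j$ the lengths of the rows and of the columns, by $d$ the number of boxes on the diagonal, and we set
$$A=\max(\lambda_1,\lambda_1'),\qquad h=\lambda_1+\lambda_1'-1.$$
Note that $A\geq\sqrt n$. The lengths of the non-trivial cycles of $\pi$ are denoted by $k_1,\dots,k_l\geq2$ and their sum by $K$. Thus $|\pi|=K-l$ is the length of $\pi$ with respect to the set of all transpositions.

For \emph{balanced} diagrams, that is for $A=O(\sqrt n)$, Biane \cite{Biane} showed that $\chi^\lambda(\pi)=O(n^{-|\pi|/2})$ when $\pi$ is fixed. Rattan and \'Sniady \cite{RS} obtained for such diagrams the uniform estimate
\begin{equation}\label{eq:RS}
|\chi^\lambda(\pi)|\leq\left(\frac{O(1)\max(1,|\pi|^2/n)}{\sqrt n}\right)^{|\pi|}
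\end{equation}
and recorded the conjecture of Moore and Russell that the maximum can be omitted. Three later estimates apply to all diagrams:
\begin{align}
\label{eq:FS} |\chi^\lambda(\pi)|&\leq\left(\frac{O(1)\max(A,|\pi|)}{n}\right)^{|\pi|},\\
\label{eq:T25} |\chi^\lambda(\pi)|&\leq\left(\frac{O(1)}{\sqrt{|\pi|}}\right)^{|\pi|}\max\left(1,\frac{h\sqrt{|\pi|}}{n}\right)^{K},\\
\label{eq:T26} |\chi^\lambda(\pi)|&\leq\left(\frac{5dh^2}{n^2}\right)^{|\pi|}.
\end{align}
The first is due to F\'eray and \'Sniady \cite{FS} and the other two to Teyssier \cite{T25,T26}. Inequality \eqref{eq:T26} settled the conjecture of Moore and Russell.

Our main result is the following theorem, which is proved in Section \ref{sec:asymp}.

\begin{theorem}[Main result]\label{theo:main}
There exists a universal constant $C$ such that for every Young diagram $\lambda$ with $n$ boxes and every $\pi\in S_n$
\begin{equation}\label{eq:main}
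|\chi^\lambda(\pi)|\leq\left(\frac{A+C\sqrt{n-A}}{n}\right)^{|\pi|}.
\end{equation}
\end{theorem}

Thus the term $|\pi|$ can be deleted from the maximum in \eqref{eq:FS} for all diagrams. Inequality \eqref{eq:T26} gives this under the assumption $dh=O(n)$, while in general $dh/n$ can be of order $\sqrt n$. Moreover, the constant in \eqref{eq:FS} becomes $1+o(1)$ as soon as $A/\sqrt n\to\infty$, and \eqref{eq:main} is non-trivial whenever $n-A>C^2$. For $A\leq a\sqrt n$ we obtain the bound of Moore and Russell with the constant $a+C$, where \eqref{eq:T26} gives a constant of order $a^2$.

In Section \ref{sec:optimal} we show that $A/n$ is the correct order of magnitude for \emph{each} diagram, that the coefficient of $A$ cannot be decreased, and that the error term cannot be replaced by $o(\sqrt n)$.

Another line of work \cite{Roichman,LS,OTT}, motivated by random walks, gives bounds with a fixed exponential rate, or bounds by powers of the dimension. We neither use these results nor claim to subsume them.

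\subsection{Comparison with Thoma's characters}

Vershik and Kerov \cite{VK} proved that if $\lambda_j/n\to\alpha_j$ and $\lambda_j'/n\to\beta_j$ for every $j$, then for fixed $\pi$ the character converges to Thoma's character
\begin{equation}\label{eq:thoma}
\prod_{1\leq i\leq l}\sum_j\left(\alpha_j^{k_i}+(-1)^{k_i-1}\beta_j^{k_i}\right).
\end{equation}
Behind Theorem \ref{theo:main} is the fact that a small modification of \eqref{eq:thoma} is an upper bound for all $n$ and all permutations.

\begin{theorem}\label{theo:thoma}
There exists a universal constant $C_1$ such that for every Young diagram $\lambda$ with $n$ boxes and every $\pi\in S_n$
\begin{equation}\label{eq:product}
|\chi^\lambda(\pi)|\leq\prod_{1\leq i\leq l}\ \sum_{1\leq j\leq d}\left[\left(\frac{\lambda_j+\varepsilon}{n}\right)^{k_i}+\left(\frac{\lambda'_j+\varepsilon}{n}\right)^{k_i}\right],
\end{equation}
where $\varepsilon=C_1\sqrt{n-A}$.
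\end{theorem}

In the regime of Vershik and Kerov the two sides of \eqref{eq:product} have the same limit if all $\beta_j$ vanish or all $k_i$ are odd.

As an example outside this regime, let $\lambda$ consist of a square and one additional row of length about $n^{3/4}$, and let $\pi$ be a product of about $n/4$ disjoint transpositions. Each of \eqref{eq:FS}--\eqref{eq:T26} bounds $|\chi^\lambda(\pi)|^{1/|\pi|}$ only by a constant. Theorem \ref{theo:main} bounds it by $O(n^{-1/4})$ and Theorem \ref{theo:thoma} by $O(n^{-1/2})$.

\subsection{Characters as Grassmann integrals}

We place two anticommuting variables in each box of $\lambda$. The character is then the Grassmann integral of a product of traces, one for each cycle (Theorem \ref{theo:grassmann}). This is an anticommutative version of the Gaussian matrix formula of F\'eray and \'Sniady \cite{FS}, and like theirs it comes from Young symmetrizers. Its advantage is that anticommuting variables are bounded operators, so the norm of each trace can be estimated separately, however many cycles there are. The use of this boundedness to control Grassmann integrals is classical in constructive field theory, see for instance \cite{GK}.

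We put half of the contribution of the fixed points on each side of the product of the remaining traces. This is an operator counterpart of Teyssier's device \cite{T26} of placing the non-trivial ribbons between two groups of single boxes in the Murnaghan--Nakayama rule.

\subsection{Long rows and columns}

The argument just described gives \eqref{eq:product} up to the factor $n^K/(n)_K\leq e^K$, where $(n)_K=n(n-1)\cdots(n-K+1)$; see Corollary \ref{cor:sigma}. To remove this factor, we first strip off the longest rows and columns with Bernstein's operator and apply the Grassmann estimate to what remains. Both steps have a free parameter for each row or column, and a convexity argument shows how to choose these parameters.

\subsection{Open problems}

\subsubsection{The value of the constant}
Our constant $C$ is effective but large. For diagrams close to a square the explicit bound \eqref{eq:T26} is numerically better. We only know that $C\geq 4/\sqrt e-1$ is necessary.

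\subsubsection{The error term for thin diagrams}
For $A\gg\sqrt n$ we do not know whether the error term $\sqrt{n-A}$ has the correct order. It cannot be replaced by $O(d)$: by Proposition \ref{prop:rectangle}, a diagram with two equal rows requires an error term of order at least $\log n$.

\section{Young diagrams and their lines}

Given a non-empty Young diagram, remove its first row if $\lambda_1\geq\lambda_1'$ and its first column otherwise. The remaining boxes form, after a translation, a Young diagram, and we repeat the operation until no box is left. The removed sets of boxes will be called the \emph{lines} of $\lambda$. (Similar decompositions are used in \cite{OTT,T25}.) We number the lines $1,\dots,N$ in the order of removal. Their lengths satisfy
$$ A=m_1\geq m_2\geq\dots\geq m_N\geq 1,\qquad m_1+\dots+m_N=n.$$

\begin{lemma}\label{lem:lines}
If $\eta\geq1$ and $\eta^2\geq n-A$, then $N\leq2\eta$. Furthermore, for every non-negative, non-decreasing function $f$
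$$\sum_{1\leq v\leq N}f(m_v)\leq\sum_{1\leq j\leq d}\big(f(\lambda_j)+f(\lambda'_j)\big).$$
\end{lemma}

\begin{proof}
Let $\kappa(\lambda)$ be the minimum of $i+j$ over all $i,j\geq0$ such that $(i+1,j+1)\notin\lambda$. Suppose that $\lambda_1\geq\lambda_1'$. The pairs with $i=0$ give at least $\lambda_1$ and the pair $(\lambda_1',0)$ gives $\lambda_1'$, so the minimum is attained at a pair with $i\geq1$. Hence the removal of the first row decreases $\kappa$ by exactly one. The case of a column is symmetric, and therefore $N=\kappa(\lambda)\leq2d$.

Every diagram contains the staircase with $\kappa$ rows. Applying this to $\lambda$ without its first line, we get $N(N-1)/2\leq n-A$. This implies $N^2\leq4\eta^2$ if $N\geq2$, and the case $N=1$ is clear.

To a line removed from one of the first $d$ rows, or from one of the first $d$ columns, we assign this row or column. Every other line has length at most $d$. Since $N\leq 2d$, we can assign to these lines distinct unused rows or columns among the first $d$, all of which have length at least $d$. This proves the last claim.
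\end{proof}

\section{Normalized characters and Grassmann integrals}

We use the notation of \cite{Macdonald} for symmetric functions, which we regard as polynomials in the power sums $p_1,p_2,\dots$. Let $H_\lambda=n!/\Tr\rho^\lambda(e)$ be the product of the hook lengths. For a formal power series $F$ in the power sums we put
$$ I_\lambda(F)=H_\lambda\,\langle F,s_\lambda\rangle .$$
By the Frobenius formula, the \emph{normalized character} $\Sigma_{k_1,\dots,k_l}=(n)_K\,\chi^\lambda(\pi)$ satisfies
\begin{equation}\label{eq:sigma}
I_\lambda\big(e^{tp_1}p_{k_1}\cdots p_{k_l}\big)=t^{n-K}\,\Sigma_{k_1,\dots,k_l}.
\end{equation}
Here and below $0^0=1$.

Let $\G$ be the complex exterior algebra with $2n$ generators $\psi_b,\bar\psi_b$ indexed by the boxes $b=(i,j)\in\lambda$. For $G\in\G$ we denote by $\int G$ the coefficient of $\prod_b\psi_b\bar\psi_b$ in $G$. We form the matrices $\Psi=(\psi_{ij})$ and $\bar\Psi=(\bar\psi_{ij})$, with zero entries outside $\lambda$, and define
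$$\omega_k=\Tr\,(\Psi\bar\Psi^T)^k .$$
These elements are even, hence central.

\begin{theorem}[Grassmann formula]\label{theo:grassmann}
For every formal power series $F$ in the power sums
$$ I_\lambda(F)=\int F(\omega_1,\omega_2,\dots).$$
\end{theorem}

\begin{proof}
Both sides depend only on the part of $F$ of degree $n$. We may therefore assume that $F$ is the product of the power sums given by all cycles of some $\pi\in S_n$, including the fixed points. Then
$$F(\omega_1,\omega_2,\dots)=\sum_{i,j}\ \prod_{1\leq s\leq n}\psi_{i(s),j(s)}\,\bar\psi_{i(\pi(s)),j(s)},$$
where $i$ and $j$ are functions on $\{1,\dots,n\}$. A summand is non-zero exactly when $T(s)=(i(s),j(s))$ is a bijection onto $\lambda$ and $(i(\pi(s)),j(s))=T(\tau(s))$ for some $\tau\in S_n$. Its integral is then $\sgn\tau$. The condition on $\tau$ says that $\tau$ belongs to the column group $C_T$ of the tableau $T$ and that $\pi\tau^{-1}$ belongs to its row group $R_T$.

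It follows that the integral is the coefficient of $\pi$ in the central element $\sum_Tc_T$, where
$$c_T=\sum_{\sigma\in R_T,\ \tau\in C_T}\sgn(\tau)\,\sigma\tau$$
is the Young symmetrizer. Each $c_T/H_\lambda$ is a primitive idempotent of type $\lambda$. Hence $\sum_Tc_T$ acts as the scalar $H_\lambda^2$ in $\rho^\lambda$ and as zero in the other irreducible representations. By Fourier inversion the coefficient of $\pi$ equals $H_\lambda\Tr\rho^\lambda(\pi)=I_\lambda(F)$.
\end{proof}

\section{Norms of the traces}

We make $\G$ a Hilbert space, with norm $\|\cdot\|_2$, by declaring the monomials orthonormal. We identify each element of $\G$ with the operator of left multiplication by it. The symbol $\|\cdot\|$ denotes the operator norm, also for matrices whose entries are operators.

\begin{lemma}\label{lem:car}
Let $X$ be an $a\times b$ matrix in which every non-zero entry is a generator of $\G$ or the adjoint of a generator, different entries corresponding to different generators. If row $v$ has $n_v$ non-zero entries, then
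$$0\leq XX^*\leq\diag(n_v+a).$$
In particular, $\|X\|^2\leq a+b$.
\end{lemma}

\begin{proof}
Let $S$ be the set of positions of the non-zero entries. These entries satisfy the canonical anticommutation relations, which determine the generated $*$-algebra up to isomorphism. We may thus replace them by the annihilation operators $c_{vw}$, $(v,w)\in S$, acting on $\bigwedge\CC^S\subseteq\bigwedge(\CC^a\otimes\CC^b)$. Since $c_{vw}c_{v'w}^*=\delta_{vv'}-c_{v'w}^*c_{vw}$, the operator $\diag(n_v)-XX^*$ is the compression to $\CC^a\otimes\bigwedge\CC^S$ of
$$\Omega=\sum_{v,v'}e_{vv'}\otimes\sum_{1\leq w\leq b}c^*_{v'w}c_{vw},$$
where $e_{vv'}$ are the matrix units. Indeed, the terms which involve a position outside $S$ have zero compression.

We view $\CC^a\otimes\bigwedge^j(\CC^a\otimes\CC^b)$ as a subspace of $(\CC^a)^{\otimes(j+1)}\otimes(\CC^b)^{\otimes j}$. On it, $\Omega$ is the sum of the transpositions of the first factor $\CC^a$ with the other $j$ factors $\CC^a$, that is, a Jucys--Murphy element. By Schur--Weyl duality and \cite{OV}, its eigenvalues are contents of boxes of diagrams with at most $a$ rows. Hence $\Omega\geq-a$.
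\end{proof}

From now on the rows and the columns of $\lambda$ will be called \emph{vertices}. A square matrix over $\G$ indexed by a set of vertices is \emph{graded} if the entries indexed by two rows or by two columns are even and the other entries are odd. Its \emph{supertrace} $\str$ is the sum of the diagonal entries indexed by rows minus the sum of those indexed by columns. Graded matrices form an algebra, in which $\str XY=\str YX$.

\begin{lemma}\label{lem:holder}
Let $X_1,\dots,X_s$ be graded matrices and let $\Delta$ be a diagonal matrix with positive real diagonal entries $\Delta_v$. Then
$$\big\|\str(\Delta^{1/2}X_1\cdots\Delta^{1/2}X_s)\big\|\leq\|X_1\|\cdots\|X_s\|\sum_v\Delta_v^{s/2}.$$
\end{lemma}

\begin{proof}
We follow the interpolation proof of H\"older's inequality. For $x\in\mathbb{R}^s$ let
$$f(x)=\sup_{y\in\mathbb{R}^s}\big\|\str(\Delta^{x_1+iy_1}X_1\cdots\Delta^{x_s+iy_s}X_s)\big\|.$$
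By the three lines theorem $f$ is logarithmically convex. It is thus enough to bound $f$ at the points with one coordinate equal to $s/2$ and the others equal to zero. At such a point all powers of $\Delta$ but one are unitary. Using cyclicity, we bring the exceptional power to the front and obtain
$$\str(\Delta^{s/2}Y)=\sum_v\pm\Delta_v^{s/2}Y_{vv},$$
where $\|Y_{vv}\|\leq\|Y\|\leq\|X_1\|\cdots\|X_s\|$.
\end{proof}

Let $r_1,\dots,r_N\in[1,2]$, and put $r_b=r_v$ for a box $b$ in line $v$. We denote by $\tilde\omega_k$ the image of $\omega_k$ under the automorphism of $\G$ which multiplies both $\psi_b$ and $\bar\psi_b$ by $\sqrt{2r_b}$.

\begin{proposition}\label{prop:norm}
If $\eta\geq1$ and $\eta^2\geq n-A$, then for every $k\geq1$
$$\|\tilde\omega_k\|\leq\sum_{1\leq v\leq N}(r_vm_v+71\eta)^k.$$
\end{proposition}

\begin{proof}
The row or column removed in step $v$ receives the number $v$, and the other vertices receive the numbers $N+1,N+2,\dots$. Then the box at the intersection of the vertices $u$ and $w$ belongs to line $\min(u,w)$. For each box $b$, lying in the row numbered $u$ and the column numbered $w$, we set
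$$M_{uw}=\sqrt{2r_b}\,\psi_b,\qquad M_{wu}=\sqrt{2r_b}\,\bar\psi_b.$$
All other entries of $M$ are zero. The matrix $M$ is graded, and since $\Tr(\bar\Psi^T\Psi)^k=-\omega_k$ we have
\begin{equation}\label{eq:str}
\str M^{2k}=2\tilde\omega_k.
\end{equation}

Write $M=U+L$, with $U$ strictly upper triangular and $L$ strictly lower triangular. Only the first $N$ rows of $U$ and the first $N$ columns of $L$ are non-zero. If $U_0$ and $L_0$ are the upper left $N\times N$ corners, then for $a,b\geq1$ the matrix $U^aL^b$ is supported in this corner and
\begin{equation}\label{eq:block}
U^aL^b=U_0^{a-1}\,(UL)\,L_0^{b-1}.
\end{equation}
Let $U^\circ,L^\circ,U_0^\circ,L_0^\circ$ be the same matrices without the factors $\sqrt{2r_b}$. We put
$$D_v=m_v+2N,\qquad \Delta_v=r_vD_v,\qquad\theta=\sqrt{21\eta},$$
and we let $D$ and $\Delta$ be the corresponding $N\times N$ diagonal matrices.

\emph{The factor $UL$.} Let $X$ consist of the first $N$ rows of $U^\circ$ followed by the first $N$ rows of $(L^\circ)^*$. Lemma \ref{lem:car} gives $0\leq XX^*\leq D\oplus D$. Therefore
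$$2(D\oplus D)^{-1/2}XX^*(D\oplus D)^{-1/2}-1$$
is a contraction, and so is its off-diagonal block $V=2D^{-1/2}U^\circ L^\circ D^{-1/2}$. Row $v$ of $U$ and column $v$ of $L$ carry the factor $\sqrt{2r_v}$, so
\begin{equation}\label{eq:UL}
UL=\Delta^{1/2}V\Delta^{1/2},\qquad\|V\|\leq1 .
\end{equation}

\emph{The factors $U_0$ and $L_0$.} Lemmas \ref{lem:lines} and \ref{lem:car} give $\|U_0\|^2\leq4\cdot2N\leq16\eta$. The first column of $U_0^\circ$ is zero. We divide the other columns into the groups $2^j\leq w<2^{j+1}$, where $2\leq 2^j\leq N$. Such a group has at most $2^j$ columns and at most $2^{j+1}$ non-zero rows. The squared norm of a matrix is at most the sum of the squared norms of its groups of columns. Since $D_w$ is non-increasing, Lemma \ref{lem:car} yields
$$\|U_0^\circ D^{1/2}\|^2\leq\sum_j3\cdot2^jD_{2^j}\leq6\sum_{2\leq w\leq N}D_w\leq6(\eta^2+2N^2)\leq54\eta^2 .$$
Hence $\|U_0\Delta^{1/2}\|^2\leq8\cdot54\eta^2\leq\theta^4$. The same reasoning applies to $L_0^*$. We conclude that
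\begin{equation}\label{eq:runs}
\|U_0^{a-1}\Delta^{1/2}\|\leq\theta^a,\qquad\|\Delta^{1/2}L_0^{a-1}\|\leq\theta^a\qquad\text{for }a\geq2.
\end{equation}

\emph{Summation.} We expand $M^{2k}$ into words $W$ in the letters $U$ and $L$. The two constant words have zero supertrace. We write any other word on a circle and divide it into maximal runs of equal letters. After a rotation it is a product of blocks \eqref{eq:block}, into which we substitute \eqref{eq:UL}. Apart from the contractions $V$, each run of length one contributes $\Delta^{1/2}$ and each longer run contributes one of the matrices in \eqref{eq:runs}. If there are $s$ runs of length one, then
$$\|\str W\|\leq\theta^{2k-s}\sum_{1\leq v\leq N}\Delta_v^{s/2}.$$
This follows from Lemma \ref{lem:holder} for $s\geq1$ and is immediate for $s=0$.

Mark those of the $2k$ gaps between consecutive letters at which the letter changes. Each set of marked gaps comes from at most two words, and $s$ is the number of letters with both neighbouring gaps marked. We sum over all sets of gaps with a transfer matrix. By \eqref{eq:str},
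$$\|\tilde\omega_k\|\leq\sum_v\Tr\begin{pmatrix}\sqrt{\Delta_v}&\theta\\ \theta&\theta\end{pmatrix}^{2k}\leq\sum_v(\Delta_v+3\theta^2)^k,$$
where we used $\Tr T^{2k}\leq(\Tr T^2)^k$ for a real symmetric matrix $T$. Finally, $\Delta_v+3\theta^2\leq r_vm_v+8\eta+63\eta$.
\end{proof}

Let $F$ be a polynomial in the power sums and let $y_1,\dots,y_N>0$. We denote by $|F|(y_1,\dots,y_N)$ the number obtained by replacing each coefficient of $F$ by its absolute value and each $p_k$ by $\sum_vy_v^k$. For a fixed $t\geq0$, we call $(B;y_1,\dots,y_N)$ a \emph{majorant} for $\lambda$ if
$$|I_\lambda(e^{tp_1}F)|\leq B\,|F|(y_1,\dots,y_N)$$
for all polynomials $F$. It is enough to check this for monomials. The empty diagram has a majorant with $B=1$ and $N=0$.

\begin{theorem}\label{theo:majorant}
Let $t\geq0$, $\eta\geq1$ and $\eta^2\geq n-A$. If $r_v\in[1,2]$ and $y_v\geq r_vm_v+71\eta$ for all $v$, then $(B;y_1,\dots,y_N)$ is a majorant for $\lambda$, where
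$$B=\prod_{1\leq v\leq N}\left(\frac{1+t^2r_v^2}{2r_v}\right)^{m_v}.$$
\end{theorem}

\begin{proof}
Let $E=e^{t\tilde\omega_1/2}=\prod_b(1+tr_b\psi_b\bar\psi_b)$, so that $\|E\|_2^2=\prod_b(1+t^2r_b^2)$. By Theorem \ref{theo:grassmann},
$$I_\lambda(e^{tp_1}F)\prod_b2r_b=\int E\,F(\tilde\omega_1,\tilde\omega_2,\dots)\,E .$$
The integral of a product pairs each monomial with the complementary one, so $|\int G_1G_2|\leq\|G_1\|_2\|G_2\|_2$. The absolute value of the right-hand side is therefore at most $\|E\|_2^2\,\|F(\tilde\omega_1,\tilde\omega_2,\dots)\|$. It remains to apply Proposition \ref{prop:norm}.
\end{proof}

For $t=1$ and $r_v=1$ we have $B=1$, and \eqref{eq:sigma} gives the following explicit estimate.

\begin{corollary}\label{cor:sigma}
If $A<n$, then
$$|\Sigma_{k_1,\dots,k_l}|\leq\prod_{1\leq i\leq l}\ \sum_{1\leq v\leq N}\big(m_v+71\sqrt{n-A}\big)^{k_i}.$$
\end{corollary}

\section{Asymptotics of characters}\label{sec:asymp}

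Our aim is now to replace $\Sigma_{k_1,\dots,k_l}=(n)_K\chi^\lambda(\pi)$ in Corollary \ref{cor:sigma} by $n^K\chi^\lambda(\pi)$, at the price of increasing the constant $71$.

For $u\geq0$ let
$$\varphi(u)=\max_{j\geq0}\,e^{-u}\frac{u^j}{j!}.$$
The maximum is attained at $j=\lfloor u\rfloor$. Differentiating on each interval $[j,j+1]$, we see that $\varphi(u)$ is non-increasing and $u\varphi(u)$ is non-decreasing. For integers $m\geq0$ we have
\begin{equation}\label{eq:stirling}
m!=\frac{m^me^{-m}}{\varphi(m)},
\end{equation}
and $1/\varphi(m)\leq e\sqrt m$ if $m\geq1$.

\begin{lemma}\label{lem:peel}
Let $\nu$ be obtained from $\lambda$ by removing the first line, of length $m$. Let $(B;y_2,\dots,y_N)$ be a majorant for $\nu$, and let $y_1>0$ be greater than $y_2,\dots,y_N$. Then $(B';y_1,\dots,y_N)$ is a majorant for $\lambda$, where
$$B'=B\cdot\frac{H_\lambda}{H_\nu}\cdot\frac{e^{ty_1}\varphi(ty_1)}{y_1^m}\prod_{w\geq2}\left(1-\frac{y_w}{y_1}\right)^{-1}.$$
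\end{lemma}

\begin{proof}
Transposition of diagrams corresponds to $p_k\mapsto(-1)^{k-1}p_k$ and thus preserves majorants. We may therefore assume that the line is a row. We use Bernstein's formula \cite[I.5, Example 29]{Macdonald}
$$s_\lambda=\sum_{j\geq0}(-1)^jh_{m+j}\,e_j^\perp s_\nu ,$$
in which $\perp$ denotes the adjoint of multiplication. Recall that $\sum_jz^jh_j^\perp$ is the substitution $p_k\mapsto p_k+z^k$ and that $\sum_j(-z)^{-j}e_j=\exp(-\sum_kp_kz^{-k}/k)$.

For a monomial $F$ we define polynomials $F_j$ by
$$\sum_{j\in\mathbb{Z}}F_jz^j=\exp\Big(-\sum_{k\geq1}\frac{p_kz^{-k}}{k}\Big)\,F(p_1+z,\,p_2+z^2,\dots).$$
Passing to adjoints in Bernstein's formula, we get
$$\langle e^{tp_1}F,s_\lambda\rangle=\sum_{j\leq m}\frac{t^{m-j}}{(m-j)!}\,\langle e^{tp_1}F_j,s_\nu\rangle .$$
The lemma follows, because $t^{m-j}/(m-j)!\leq e^{ty_1}\varphi(ty_1)\,y_1^{j-m}$ and
\[
\sum_j|F_j|(y_2,\dots,y_N)\,y_1^j\leq\exp\Big(\sum_{k\geq1}\sum_{w\geq2}\frac{y_w^k}{k\,y_1^k}\Big)\,|F|(y_1,\dots,y_N).\qedhere
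\]
\end{proof}

\begin{proposition}\label{prop:radii}
There exists a universal constant $\Gamma\geq1$ for which the following holds. Suppose that $A<n$ and $\pi\neq e$, and put $\eta=\sqrt{n-A}$ and $\delta=K/n$. Let $x_1\geq\dots\geq x_N$ satisfy $m_v\leq x_v\leq(1+\delta)m_v$. Then
$$|\chi^\lambda(\pi)|\leq\exp\Big(\sum_v\mathcal{E}_v\Big)\prod_{1\leq i\leq l}\sum_v\left(\frac{x_v+73\eta}{n}\right)^{k_i},$$
where
$$\mathcal{E}_v=-\frac{\delta}{6}(x_v-m_v)+\begin{cases}0&\text{if }x_v=(1+\delta)m_v,\\ \Gamma\delta\eta&\text{otherwise.}\end{cases}$$
\end{proposition}

\begin{proof}
We put $t=1-\delta$ and $y_v=x_v+71\eta+N-v$. Then $y_v\leq x_v+73\eta$, and $y_v-y_w\geq w-v$ for $v<w$. We call line $v$ \emph{long} if $m_v>\Gamma\eta/\delta^2$ and \emph{short} otherwise. The constant $\Gamma\geq1$ will be fixed below.

The short lines are the lines of the diagram which remains after the long ones are removed. We apply Theorem \ref{theo:majorant} to this diagram, with our $\eta$ and with $r_v=x_v/m_v$. Then we put the long lines back one at a time, using Lemma \ref{lem:peel}. The result is a majorant $(\prod_vB_v;y_1,\dots,y_N)$ for $\lambda$, where $B_v$ is the factor contributed by line $v$. By \eqref{eq:stirling},
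$$t^{n-K}(n)_K=n^Ke^{-\delta n}\,\frac{\varphi(tn)}{\varphi(n)},$$
so \eqref{eq:sigma} gives
\begin{equation}\label{eq:assembled}
|\chi^\lambda(\pi)|\leq\frac{\varphi(n)}{\varphi(tn)}\prod_v\big(e^{\delta m_v}B_v\big)\prod_{1\leq i\leq l}\sum_v\left(\frac{y_v}{n}\right)^{k_i}.
\end{equation}
The factor $\varphi(n)/\varphi(tn)$ is at most one. We discard it if all lines are short, and otherwise we include it in the contribution of the first line.

Fix a line $v$ and write $m,x,y,r$ for $m_v,x_v,y_v,r_v$. Let
$$g(u)=t(u-m)-m\log(u/m).$$
Since $0\leq x-m\leq\delta m$, we have
$$g(x)\leq-\delta(x-m)+\frac{(x-m)^2}{2m}\leq-\frac\delta2(x-m).$$
It is therefore enough to show that the contribution of line $v$ to \eqref{eq:assembled} is at most $e^{g(x)+\epsilon}$, where
\begin{equation}\label{eq:loss}
\epsilon\leq\Gamma\delta\eta,\qquad\text{and}\qquad\epsilon\leq\frac{\delta^2m}{3}\quad\text{if }x=(1+\delta)m.
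\end{equation}

\emph{Short lines.} Here $tr\leq1$ and $e^{\delta m}B_v=e^{g(x)+\epsilon}$ with
$$\frac{\epsilon}{m}=\log\frac{1+t^2r^2}{2}+1-tr=\int_{tr}^1\frac{(1-u)^2}{1+u^2}\,du\leq\frac{(1-tr)^3}{3}.$$
We have $1-tr\leq\delta$ and $m\delta^3\leq\Gamma\delta\eta$. If $x=(1+\delta)m$, then $1-tr=\delta^2$. This proves \eqref{eq:loss}.

\emph{Long lines.} Let $H_v$ be the product of the hook lengths of the boxes of line $v$, and let $Q=\prod_{w>v}(1-y_w/y)^{-1}$. By Lemma \ref{lem:peel} and \eqref{eq:stirling},
$$e^{\delta m}B_v=e^{g(x)}\cdot e^{g(y)-g(x)}\cdot\frac{H_v}{m!}\cdot Q\cdot\frac{\varphi(ty)}{\varphi(m)} .$$
Note that $m\geq\eta$ and $m\leq y\leq75m$. We claim that each of the last four factors is at most $e^{O(\beta)}$, where
$$\beta=\frac{\eta^2}{m}\log\frac{em}{\eta}$$
and the implied constants are absolute and independent of $\Gamma$.

(a) Since $t\leq m/x$, for $u\geq x$ we have $g'(u)\leq m/x-m/u\leq(u-x)/m$. Hence $g(y)-g(x)\leq(73\eta)^2/(2m)$.

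(b) The hook lengths in line $v$ are $m+1-j+c_j$ for $1\leq j\leq m$, where $c_1\geq\dots\geq c_m\geq0$ and $\sum_jc_j\leq\eta^2$. Thus
$$\log\frac{H_v}{m!}=\sum_j\log\Big(1+\frac{c_j}{m+1-j}\Big).$$
Put $c=2\eta^2/m$. The terms with $j\leq m/2$ sum to at most $c$. In the other terms $c_j\leq c$, so they sum to at most
$$\int_0^m\log(1+c/u)\,du\leq c+c\log(1+m/c)=O(\beta).$$

(c) We have $\sum_{w\geq2}y_w\leq2\eta^2+73\eta N\leq148\eta^2$. The factors of $Q$ with $y_w\leq y/2$ therefore contribute at most $\exp(296\eta^2/m)$. The other factors correspond to $w=v+1,\dots,v+J$ with $J\leq296\eta^2/m$. Since $y-y_w\geq w-v$, their product is at most
$$\frac{y^J}{J!}\leq\left(\frac{m^2}{\eta^2}\right)^J\exp\left(\frac{\eta^2y}{m^2}\right)=e^{O(\beta)}.$$

(d) If $v\geq2$, then $\varphi(ty)/\varphi(m)\leq e\sqrt m$. In this case $m\leq\eta^2$, so $\beta\geq1$ and
$$\log m=\log\frac{\eta^2}{m}+2\log\frac m\eta\leq2\beta.$$
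If $v=1$, we include the factor $\varphi(n)/\varphi(tn)$. The monotonicity properties of $\varphi$ give
$$\frac{\varphi(ty)}{\varphi(m)}\cdot\frac{\varphi(n)}{\varphi(tn)}\leq\frac{\varphi(tm)}{\varphi(tn)}\leq\frac nm=1+\frac{\eta^2}{m}\leq e^\beta.$$

This proves the claim, so we may take $\epsilon=C_0\beta$ with an absolute constant $C_0\geq1$. The inequality $u\log(e/u)\leq2\sqrt u$, applied to $u=\eta/m<\delta^2/\Gamma$, shows that $\beta\leq2\delta\eta/\sqrt\Gamma$. We choose $\Gamma=(6C_0)^2$. Then $\epsilon\leq\delta\eta/3\leq\delta^2m/3$, which proves \eqref{eq:loss}.
\end{proof}

It remains to choose the numbers $x_v$.

\begin{theorem}\label{theo:lines}
Let $C_1=73+6\Gamma$. For every Young diagram $\lambda$ with $n$ boxes and every $\pi\in S_n$
$$|\chi^\lambda(\pi)|\leq\prod_{1\leq i\leq l}\ \sum_{1\leq v\leq N}\left(\frac{m_v+C_1\sqrt{n-A}}{n}\right)^{k_i}.$$
\end{theorem}

\begin{proof}
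If $A=n$ or $\pi=e$, both sides are equal to one. Otherwise we use the notation of Proposition \ref{prop:radii}. Let $P_k=\sum_v(m_v+C_1\eta)^k$, and for $u\geq0$ let
$$\Theta(u)=\sum_{1\leq i\leq l}\frac{(u+73\eta)^{k_i}}{P_{k_i}},\qquad\Xi(u)=\Theta(u)-\frac{\delta u}{6}.$$
The function $\Theta$ is increasing. The function $\Xi$ is convex and tends to infinity, so it attains its minimum at some $u_*\geq0$. Let $x_v$ be the point of the interval $[m_v,(1+\delta)m_v]$ which is nearest to $u_*$. The sequence $(x_v)$ is non-increasing.

The inequality $\log u\leq u-1$ gives
$$\log\prod_{1\leq i\leq l}\frac{\sum_v(x_v+73\eta)^{k_i}}{P_{k_i}}\leq\sum_v\big(\Theta(x_v)-\Theta(m_v+6\Gamma\eta)\big).$$
By Proposition \ref{prop:radii} it is enough to check that for every $v$
\begin{equation}\label{eq:each}
\mathcal{E}_v+\Theta(x_v)\leq\Theta(m_v+6\Gamma\eta).
\end{equation}
If $x_v=(1+\delta)m_v$, then $\Xi(x_v)\leq\Xi(m_v)$, so the left-hand side of \eqref{eq:each} is at most $\Theta(m_v)$. If $x_v<(1+\delta)m_v$, then $x_v=\max(m_v,u_*)$ minimizes $\Xi$ on the whole half-line $[m_v,\infty)$. In particular $\Xi(x_v)\leq\Xi(m_v+6\Gamma\eta)$, which is \eqref{eq:each}.
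\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{theo:thoma}]
Apply Lemma \ref{lem:lines} with $f(u)=(u+\varepsilon)^{k_i}$ to each factor in Theorem \ref{theo:lines}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We may assume that $A<n$. Let $\varepsilon=C_1\sqrt{n-A}$; by Lemma \ref{lem:lines} we have $N\varepsilon\leq2C_1n$. For $k\geq2$ the mean value theorem gives $(m+\varepsilon)^{k-1}\leq\varepsilon^{k-1}+(k-1)m(m+\varepsilon)^{k-2}$. Hence
$$(m+\varepsilon)^k=m(m+\varepsilon)^{k-1}+\varepsilon(m+\varepsilon)^{k-1}\leq m(m+2\varepsilon)^{k-1}+\varepsilon^k .$$
Summing over the lines, we obtain
$$\sum_v(m_v+\varepsilon)^k\leq n(A+2\varepsilon)^{k-1}+2C_1n\,\varepsilon^{k-1}\leq n\big(A+(2+2C_1)\varepsilon\big)^{k-1}.$$
Since $\sum_i(k_i-1)=|\pi|$, Theorem \ref{theo:lines} gives \eqref{eq:main} with $C=(2+2C_1)C_1$.
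\end{proof}

We also record a bound in terms of the size of the support.

\begin{corollary}
If $\pi\in S_n$ moves $K$ points, then
$$|\chi^\lambda(\pi)|\leq\Bigg(\sum_{1\leq j\leq d}\frac{\lambda_j^2+(\lambda_j')^2}{n^2}+\frac{C\sqrt{n-A}}{n}\Bigg)^{K/2}.$$
\end{corollary}

\begin{proof}
For $k\geq2$ we have $\sum_v(m_v+\varepsilon)^k\leq\big(\sum_v(m_v+\varepsilon)^2\big)^{k/2}$. Moreover,
$$\sum_v(m_v+\varepsilon)^2\leq\sum_vm_v^2+(2+2C_1)\varepsilon n.$$
The claim follows from Theorem \ref{theo:lines} and Lemma \ref{lem:lines}.
\end{proof}

\section{Optimality of the bound}\label{sec:optimal}

Together with Theorem \ref{theo:main}, the next proposition shows that $\max_{\pi\neq e}|\chi^\lambda(\pi)|^{1/|\pi|}$ lies between two universal multiples of $A/n$, for every diagram.

\begin{proposition}
Let $\lambda$ have $n\geq2$ boxes and let $\pi$ be a cycle of length $h=\lambda_1+\lambda_1'-1$. Then
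$$|\chi^\lambda(\pi)|\geq\left(\frac{A}{8en}\right)^{|\pi|}.$$
\end{proposition}

\begin{proof}
There is exactly one rim hook of length $h$. Its removal leaves the diagram $\nu$ obtained from $\lambda$ by deleting the first row and the first column. By the Murnaghan--Nakayama rule,
$$|\chi^\lambda(\pi)|=\frac{H_\lambda}{H_\nu\,(n)_h}\geq\frac{h\,(\lambda_1-1)!\,(\lambda_1'-1)!}{n^h}\geq\frac hn\left(\frac{h-1}{2en}\right)^{h-1}.$$
It remains to note that $h/n\geq1/h\geq2^{-(h-1)}$ and $h-1\geq A/2$.
\end{proof}

Rectangles show that the coefficient of $A$ in \eqref{eq:main} is optimal, even for permutations of full support, and that an error term of order $\sqrt n$ is needed.

\begin{proposition}\label{prop:rectangle}
Let $\lambda$ have $p$ rows of length $q$, where $p\leq q$ and $q$ is even. Let $\pi$ be an involution without fixed points. Then
$$|\chi^\lambda(\pi)|\geq(A/n)^{|\pi|}.$$
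Moreover, as $q\to\infty$,
$$n\,|\chi^\lambda(\pi)|^{1/|\pi|}=\begin{cases}\big(4/\sqrt e+o(1)\big)A&\text{for }p=q,\\ A+\log n+O(1)&\text{for }p=2.\end{cases}$$
\end{proposition}

\begin{proof}
The diagram has empty $2$-core. For such diagrams $|\Tr\rho^\lambda(\pi)|$ equals $2^{n/2}(n/2)!$ divided by the product of the even hook lengths \cite{FL}. Hence $|\chi^\lambda(\pi)|$ is the product of the odd hook lengths divided by $(n-1)!!$.

The hook lengths in each row are $q$ consecutive positive integers, so the odd ones have product at least $(q-1)!!$. We divide the factors of $(n-1)!!$ into $q/2$ groups of $p$ consecutive odd numbers. The $i$-th group has arithmetic mean $p(2i-1)$, so $(n-1)!!\leq p^{n/2}\big((q-1)!!\big)^p$. Thus $|\chi^\lambda(\pi)|\geq p^{-n/2}=(A/n)^{|\pi|}$.

For $p=q$ the geometric mean of the odd hook lengths is asymptotic to
$$q\exp\int_0^1\!\!\int_0^1\log(u+w)\,du\,dw=4e^{-3/2}q,$$
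while the geometric mean of the factors of $(n-1)!!$ is asymptotic to $n/e$. For $p=2$ we have $|\pi|=q$, and Stirling's formula gives
\[
|\chi^\lambda(\pi)|=\frac{(q-1)!!\,(q+1)!!}{(2q-1)!!}\sim\sqrt2\,q\,2^{-q}.\qedhere
\]
\end{proof}

\end{document}
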